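\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cond}[thm]{Condition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\GG}{\mathcal G}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\spr}{\operatorname{spr}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\done}{\quad$\blacksquare$\medskip}

\begin{document}
\title{Sharp Conditions for the Persistence of Invariant Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the rate conditions under which compact invariant manifolds are known to persist are also necessary. For every real $r>1$, a closed invariant manifold of positive dimension in a Banach manifold persists under $C^r$ perturbation, as an isolated $C^r$ manifold, if and only if it is $r$-normally hyperbolic. The ambient map need be neither invertible nor compact. This answers a question left open by Ma\~n\'e's theorem for $r=1$, even for diffeomorphisms in finite dimensions. For attracting overflowing manifolds we obtain the same equivalence, including $r=1$ in Hilbert manifolds, so that the persistence theorem of Jones and Shkoller becomes a characterization. An example shows that the restriction to positive dimension cannot be removed.
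\end{abstract}

\tableofcontents

\section{Introduction}

Let $S$ be a map of a Banach manifold, for instance the time-$\tau$ map of a nonlinear PDE, and let $M$ be a compact submanifold which is invariant or overflowing invariant under $S$. Jones \& Shkoller \cite{JS} proved that an overflowing submanifold of a Hilbert manifold survives every $C^1$-small perturbation of $S$ under two rate conditions: the linearization contracts the normal bundle, and it does so more strongly than it contracts any tangent vector. This extends the finite-dimensional theorems of Fenichel \cite{Fe} and Hirsch, Pugh, \& Shub \cite{HPS}. The sufficiency of such conditions is now known in great generality; see Bates, Lu, \& Zeng \cite{BLZ1,BLZ2,BLZ3} and Chen \cite{Ch} for Banach spaces, and Eldering \cite{El} for noncompact manifolds.

Much less is known about the converse. Ma\~n\'e \cite{Ma} proved that a closed invariant manifold of a finite-dimensional diffeomorphism is normally hyperbolic if it persists, as an isolated $C^1$ manifold, under all $C^1$ perturbations. Eldering \cite[\S1.2.1]{El} records the corresponding statement for $r>1$ as open, and Berger \& Bounemoura \cite[Question 1]{BB} ask, more generally, which $C^r$ submanifolds persist under $C^r$ perturbations. (Necessary conditions in finite dimensions are also discussed in the earlier monograph \cite{BK}, which we have not been able to consult.) We know of no converse in infinite dimensions.

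We prove two such converses.
\begin{itemize}
\item For every real $r>1$, a closed manifold of positive dimension is $C^r$-persistent if and only if it is $r$-normally hyperbolic (Theorem \ref{thmA}). Both normal subbundles may be infinite-dimensional.
\item An overflowing manifold persists as an attracting $C^r$ manifold if and only if Fenichel's rate conditions of order $r$ hold (Theorem \ref{thmB}). Here $r>1$ in Banach manifolds and $r\ge1$ in Hilbert manifolds. The case $r=1$ is the setting of \cite{JS}.
\end{itemize}
In both results we assume only that the perturbed manifolds are bounded in $C^r$. Their convergence to $M$ is a conclusion.

For $r>1$ one cannot freely alter the derivative along an orbit, nor appeal to the $C^1$ closing lemma. Instead we test persistence against waves of length $s$ and height $s^r$. As $s\to0$, this shows that the linearized normal equation is invertible in sequence spaces weighted by the cotangent dynamics on $M$. The resulting splitting is hyperbolic except possibly over periodic sinks and sources, which we treat separately. Deriving dichotomies from invertibility is classical \cite{He,CL}, and oscillating test functions are familiar from the spectral theory of weighted composition operators. The perturbation we use near sinks is modeled on the standard examples of loss of smoothness \cite{Fe}, \cite[\S1.2.1]{El}.

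Our results have two limitations. As in \cite{Ma}, and in the numerical applications of \cite{JS}, we perturb within the class of maps, not within the class of flows. Also, for $r=1$ we treat only attracting manifolds in the Hilbert setting; the general infinite-dimensional case $r=1$ is not settled here.

Section 2 contains the definitions and the known sufficiency theorem. Closed manifolds are treated in Section 3 and overflowing manifolds in Section 4. Section 5 gives a consequence for gradient-like PDEs. The appendix exhibits a persistent fixed point which is not hyperbolic.

\section{Conditions for persistence}

\subsection{Geometry and definitions}

Write $r=k+\alpha\ge1$, with $k$ an integer and $0<\alpha\le1$. For noninteger $r$, $C^r$ denotes the H\"older class. In all cases the $C^r$ norm $\|\cdot\|_r$ is equivalent to the $C^k$ norm plus the $\alpha$-H\"older seminorm of $D^k$. With $\Delta_vh=h(\cdot+v)-h$, we have
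\begin{equation}\label{diff}
|\Delta_v^{k+1}h|\le K\|h\|_r|v|^r .
\end{equation}
We write $m(L)=\|L^{-1}\|^{-1}$, and $\spr L$ for the spectral radius.

Let $M$ be compact with $\dim M\ge1$. We work in a tubular neighborhood of class $C^{k+1}$, so that $M$ is the zero section of a smooth Banach bundle $\pi:N\to M$. Every compact $C^{k+1}$ submanifold of a Banach space has such a neighborhood, and the hypotheses of \cite{JS} provide one of class $C^1$. Points of $N$ are written $(x,y)$, and norms of maps are computed in a fixed finite atlas of trivializations.

Let $V=\{(x,y):x\in M,\ |y|<\rho\}$. We consider a $C^{k+1}$ map $S=(S_1,S_2):V\to N$ with $S(x,0)=(f(x),0)$, and take $\rho$ so small that its derivatives are bounded. There are two cases.

\emph{Closed case.} $M$ has no boundary and $f$ is a diffeomorphism of $M$.

\emph{Overflowing case.} $M$ may have boundary, $N$ extends over a manifold $M'$ of the same dimension containing $M$ in its interior, and $f:M\to\inte M'$ is an embedding with $M\subset f(\inte M)$. We put $g=f^{-1}|_M$. We take $\rho$, and the number $\kappa$ below, so small that for $\|G-S\|_r\le\kappa$ all points $z\in V$ with $\pi G(z)\in M$ lie over a fixed compact subset of $\inte M$.

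Let $A^n(x)=Df^n(x)$, let $B(x)=\partial_yS_2(x,0):N_x\to N_{f(x)}$, and let $B^n(x)=B(f^{n-1}x)\cdots B(x)$.

\begin{cond}[$r$-normal hyperbolicity]\label{NH}
There are a continuous $B$-invariant splitting $N=E^s\oplus E^u$, with $B$ invertible on $E^u$, and constants $K$ and $\theta<1$ such that for $n\ge0$
\begin{align*}
\|B^n(x)|_{E^s}\|&\le K\theta^n\min\{1,m(A^n(x))\}^r,\\
\|(B^n(x)|_{E^u})^{-1}\|&\le K\theta^n\max\{1,\|A^n(x)\|\}^{-r}.
\end{align*}
In the overflowing case we require $E^u=0$, and the first inequality for $x\in g^n(M)$.
\end{cond}

This is the usual pointwise notion, written for the induced action on the normal bundle. For overflowing $M$ and $r=1$, it says that some iterate of $S$ satisfies the stability and smoothing conditions of \cite{JS}.

\begin{defn}\label{pers}
(a) In the closed case, let $\Inv G$ be the union of all two-sided orbits of $G$ in $V$. We call $M$ \emph{$C^r$-persistent} if there are $\rho,\kappa,K_0>0$ such that, for every $C^r$ map $G:V\to N$ with $\|G-S\|_r\le\kappa$, the set $\Inv G$ is the graph of a $C^r$ section $u_G$ with $\|u_G\|_r\le K_0$.

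(b) In the overflowing case, we call $M$ \emph{stably $C^r$-persistent} if there are $\rho,\kappa,K_0>0$ such that every such $G$ admits a $C^r$ section $u_G$ over $M$, with $\|u_G\|_r\le K_0$ and $\|u_G\|_0\le\rho/2$, whose graph $M_G$ has two properties. First, $G(M_G)\cap\pi^{-1}M=M_G$. Second, for every $c>0$, all sufficiently long $G$-orbit segments in $V$ end at points with $|y-u_G(x)|\le c$.
\end{defn}

Part (a) is the $C^r$ version of Ma\~n\'e's definition, with convergence of $u_G$ weakened to boundedness.

\subsection{Sufficiency}

The next statement is the classical persistence theorem \cite{Fe,HPS,JS,BLZ1,BLZ2,BLZ3}. We recall the argument briefly to fix its form. It is not used in the proofs of necessity.

\begin{prop}\label{suff}
Under Condition \ref{NH}, $M$ is $C^r$-persistent in the closed case and stably $C^r$-persistent in the overflowing case. Moreover, $\|u_G\|_r\to0$ as $\|G-S\|_r\to0$.
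\end{prop}

\paragraph{Proof.}
Fix a large $n$. For a $C^1$-small section $u$, the map $G^n$ sends the graph of $u$ to the graph of a section $\Gamma u$, and induces a map $F_u$ on the base. Let $\Pi$ be the projection onto $E^s$ and let $J=(B^n|_{E^u})^{-1}(I-\Pi)$. Replace both by close smooth approximations, identify nearby fibers by a connection, and set
\[
\mathcal Tu=u-\Pi d+J(d\circ F_u),\qquad d=u-\Gamma u .
\]
For $G=S$, the linear part of $\mathcal T$ is, up to the approximation, $u\mapsto\Pi(B^nu)\circ f^{-n}+J(u\circ f^n)$. Let $|\cdot|_l$ be the top-order seminorm of $C^l$, for $l\in\{0,\dots,k,r\}$. The chain rule and Condition \ref{NH} give, for small $u$,
\[
|\mathcal Tu|_l\le\tfrac12|u|_l+\omega\Big(\|G-S\|_r+\sum_{i<l}|u|_i\Big),\qquad \omega(0+)=0 .
\]
So for $G$ near $S$, $\mathcal T$ preserves a set $\{|u|_l\le\delta_l\}$, where $\delta_0\ll\dots\ll\delta_r$ are as small as we wish, and it is a $C^0$ contraction there. Its iterates converge to a $C^r$ section $u_G$ with the same bounds. This follows by interpolation for noninteger $r$, and by the fiber contraction theorem \cite{HP} for integer $r$.

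At the fixed point $\Pi d=J(d\circ F_u)$. The two sides lie close to complementary subbundles, which forces $d=0$. Along any $G^n$-orbit in $V$, the differences $y_j-u_G(x_j)$ solve a linear equation which, for small $\rho$, is a small perturbation of one with an exponential dichotomy. Hence they vanish on two-sided orbits, and decay exponentially if $E^u=0$. This gives isolation, or attraction, and thereby also invariance under $G$ itself.\done

\subsection{Preliminaries for the converse}

From now on $M$ is persistent in the relevant sense. Call $S'$ \emph{admissible} if it satisfies the assumptions made on $S$ in Section 2.1 and $\|S'-S\|_r<\kappa/2$. The letter $K$ denotes constants which are the same for all admissible maps, all orbits and all lengths of time.

We perturb an admissible map by composing it with a map $T$ of $N$. There is a uniform $\eps>0$ such that Definition \ref{pers} applies to $T\circ S'$ whenever $\|T-\mathrm{id}\|_r\le\eps$ on a fixed bounded tube. Usually $T$ is the translation $T_\phi(x,y)=(x,y+\phi(x))$ by a section $\phi$.

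Apply the Kupka--Smale theorem to the base map, and lift the perturbation to $N$ by parallel transport. This shows that every admissible map is a limit of admissible maps with only countably many periodic points in $M$. Since $\dim M\ge1$, we obtain a reduction.
\begin{itemize}
\item[(R)] Suppose that a statement about a finite orbit segment has uniform constants and passes to limits in $(S',x)$. Then it suffices to prove it for nonperiodic $x$ in a residual set, for each admissible $S'$.
\end{itemize}

We also need three facts from ergodic theory. Let $h$ be a continuous map of a compact metric space. Let $a_n$ be continuous functions with values in $[-\infty,\infty)$ such that $a_{n+l}\le a_l+a_n\circ h^l$.
\begin{itemize}
\item[(E1)] There is an ergodic measure $\mu$ with $\lim\frac1n\max a_n=\inf\frac1n\int a_n\,d\mu$ \cite[Appendix A]{Mo}.
\item[(E2)] Let $\mu$ be ergodic with $\lambda=\inf\frac1n\int a_n\,d\mu>-\infty$, and let $\delta>0$. For almost every $x$ there are $l_0$ and infinitely many $n$ such that $a_n(x)-a_{n-l}(h^lx)\ge(\lambda-\delta)l$ for $l_0\le l\le n$ \cite[Proposition 4.2]{KM}.
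\item[(E3)] If $h$ is a $C^1$ embedding of $M$ in $\inte M$, $\mu$ is ergodic, and $\int\log\|Dh^n\|\,d\mu<0$ for some $n$, then $\mu$ is carried by a hyperbolic periodic sink of $h$.
\end{itemize}
The last fact is standard. By Birkhoff's theorem and uniform continuity, a set of positive measure consists of recurrent points $x$ such that $\|Dh^{ni}\|\to0$ uniformly on a ball about $x$. Some iterate contracts that ball into itself, so the recurrent point $x$ lies on a sink. Sinks are countable, so $\mu$ has an atom on one of them.

\section{Closed invariant manifolds}

In this section $r>1$, so that $k\ge1$, and $M$ is closed and $C^r$-persistent. For $x\in M$ and $0\ne\eta\in T_x^*M$, put
\[
x_j=f^j(x),\qquad B_j=B(x_j),\qquad \eta_j=\eta\circ A^j(x)^{-1}\qquad(j\in\mathbb Z).
\]
For sequences $\xi_j\in N_{x_j}$, define
\[
(\LL\xi)_j=\xi_j-B_{j-1}\xi_{j-1},\qquad \|\xi\|_\eta=\sup_j|\eta_j|^r|\xi_j| .
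\]

\subsection{Oscillating invariant graphs}

Use the coordinates $(p+s\zeta,s^r\hat y)$ near $p\in M$, and the analogous ones near $f(p)$. Since $S_2(\cdot,0)=0$ and $r>1$, in these coordinates
\begin{equation}\label{blow}
S\longrightarrow\big[(\zeta,\hat y)\mapsto(A^1(p)\zeta,B(p)\hat y)\big]\qquad(s\to0)
\end{equation}
in $C^{k+1}$ on bounded sets, uniformly in $p$. The term $s^{r-1}\partial_yS_1\,\hat y$ would survive if $r=1$.

\begin{lemma}\label{inj}
$\|\xi\|_\eta\le K\|\LL\xi\|_\eta$ for all $x$, $\eta$ and all finitely supported $\xi$.
\end{lemma}

\paragraph{Proof.}
By (R), assume that $x$ is not periodic. Let $\xi_j=0$ for $|j|\ge n$. Choose a small ball $O$ about $x$ such that the sets $f^j(O)$, $|j|\le n$, are disjoint and lie in charts, where we regard the $\xi_j$ as constant sections. Let $\chi$ be a bump function in $O$ with $0\le\chi\le\chi(x)=1$, and let $\varphi$ be smooth with $\varphi(x)=0$ and $d\varphi(x)=\eta$. With $\chi_j=\chi\circ f^{-j}$ and $\varphi_j=\varphi\circ f^{-j}$, set
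\[
u_s=s^r\sum_j\chi_j\cos(\varphi_j/s)\,\xi_j .
\]
Since $u_s\to0$ in $C^1$, $S$ maps its graph bijectively onto the graph of a section, which we write as $u_s-\phi_s$. By (\ref{blow}), for $p\in f^j(O)$ the function $s^{-r}\phi_s(p+s\zeta)$ differs from the plane wave
\[
\chi_j(p)\cos\big(\varphi_j(p)/s+d\varphi_j(p)\zeta\big)\,\big(\xi_j-B(f^{-1}p)\xi_{j-1}\big)
\]
by $o(1)$ in $C^{k+1}$ on bounded sets, uniformly in $p$. This controls the H\"older quotients of $D^k\phi_s$ at distances below $Rs$, for any fixed $R$. At larger distances they are $O(R^{-\alpha})$. Hence, if $O$ is small enough,
\[
\limsup_{s\to0}\|\phi_s\|_r\le K\|\LL\xi\|_\eta .
\]
Scale $\xi$ so that the right side equals $\eps/2$. The graph of $u_s$ is a union of two-sided orbits of $G=T_{\phi_s}\circ S$. Therefore $u_s=u_G$, and $\|u_s\|_r\le K_0$.

Choose $v\in T_{x_j}M$ with $\eta_j(v)=\pi$ and $|v|=\pi/|\eta_j|$. Then $s^{-r}\Delta_{sv}^{k+1}u_s(x_j)\to(-2)^{k+1}\xi_j$, and (\ref{diff}) gives $|\eta_j|^r|\xi_j|\le K$.\done

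\subsection{The response to a localized perturbation}

We next prescribe the perturbation rather than the graph. The perturbation will not tend to zero in $C^r$, and no compactness is available, so we must first show that the graph approaches $M$.

\begin{lemma}\label{anchor}
There is $\eps_1>0$ such that the following holds for each admissible $S$ and each $x$ in a residual subset of $M$. Let $\phi_s$ be smooth sections, supported in balls shrinking to $x$, with $\|\phi_s\|_r\le\eps_1$ and $\|\phi_s\|_k\to0$. Let $G_s=T_{\phi_s}\circ S$ and $u_s=u_{G_s}$. Then $\|u_s\|_k\to0$.
\end{lemma}

\paragraph{Proof.}
We first show that $u_s(x)\to0$. Otherwise, along a subsequence, there are unit functionals $\ell_s$ on the model fiber with $\ell_s(u_s(x))\ge c>0$. The $u_s$ are uniformly Lipschitz, so $\ell_s(u_s-\phi_s)\ge c/2$ on the support of $\phi_s$ for small $s$. Take a smooth $\vartheta:\mathbb R\to[0,1]$ with $\vartheta(0)=0$ and $\vartheta(t)=1$ for $|t|\ge c/2$, and put
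\[
T_s(p,y)=\big(p,\ y+\vartheta(\ell_sy)\phi_s(p)\big).
\]
Then $\|T_s-\mathrm{id}\|_r\le K\eps_1+o(1)\le\eps$. The map $T_s\circ S$ agrees with $S$ on $M$ and with $G_s$ on the graph of $u_s$. So $\Inv(T_s\circ S)$ contains two different graphs, a contradiction.

Since $G_s\to S$ uniformly, invariance and the Lipschitz bound now give $u_s(x_j)\to0$ for every $j\ge0$. Also, if $x$ is not in the closure of the two-sided $f$-orbit of a point $p$, then that orbit is a $G_s$-orbit for small $s$, so $u_s(p)=0$. By equicontinuity and interpolation, it remains to show that points of these two kinds are dense for generic $x$.

For $W$ in a countable base of $M$, let $W^+=\bigcup_{j\ge0}f^{-j}W$ and $W^*=\bigcup_{j\in\mathbb Z}f^jW$. Take $x$ outside the boundaries of all these open sets. If $x\in W^+$, then $W$ contains a point of the first kind. If $x\notin\overline{W^*}$, every point of $W$ is of the second kind.

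In the remaining case, there are $l>0$ and a neighborhood $O$ of $x$ with $f^{-l}O\subset W$ and $O\cap W^+=\emptyset$. Then $f^jO\cap O=\emptyset$ for $j\ge l$, so every orbit visits $O$ finitely often. Any point of $W$ off the orbit of $x$ is then of the second kind.\done

\begin{lemma}\label{surj}
Let $|\eta|=1$, $w\in N_x$, $n\ge1$ and $\delta>0$. There are $\xi_j\in N_{x_j}$, $|j|\le n$, with $|\eta_j|^r|\xi_j|\le K|w|$ and
\[
|(\LL\xi)_j-\delta_{j0}w|\le\delta\qquad(-n<j\le n).
\]
\end{lemma}

\paragraph{Proof.}
By (R), assume that $x$ is nonperiodic and as in Lemma \ref{anchor}. Let $|w|=1$. Fix a bump function $\chi$ equal to $1$ on the ball of radius $2$, and a large $R$. Define
\[
\phi_s(x+s\zeta)=\eps_2s^r\chi(\zeta/R)\cos(\eta\zeta)\,w .
\]
For a small $\eps_2$, independent of $R$ and $s$, Lemma \ref{anchor} gives $\|u_s\|_k\to0$. The diffeomorphisms $F_s=S_1(\cdot,u_s)$ are thus bounded in $C^r$ and tend to $f$ in $C^k$. Invariance reads
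\begin{equation}\label{inv}
(u_s-\phi_s)\circ F_s=S_2(\cdot,u_s).
\end{equation}

Write $\approx$ if the difference of two functions tends to zero in the $\alpha$-H\"older norm. If $h_s$ is bounded in $C^r$ and tends to zero in $C^k$, then in charts
\begin{align}
D^k(h_s\circ F_s^j)&\approx(D^kh_s\circ F_s^j)[A^j\cdot,\dots,A^j\cdot],\label{c1}\\
D^k\big(S_2(\cdot,u_s)\big)&\approx B\,D^ku_s.\label{c2}
\end{align}
To see this, expand by the chain rule. Derivatives of $h_s$ and $u_s$ of order less than $k$ tend to zero in $C^1$. So does $(\partial_x^kS_2)(\cdot,u_s)$, because $S_2(\cdot,0)=0$. Each remaining error is a product of two factors which are bounded in the H\"older norm and tend to zero uniformly.

Suppose that the H\"older seminorm of $D^kh_s$ on a neighborhood of $x_j$ is at most $\beta+o(1)$. Then (\ref{c1}) gives, for fixed $v\in T_xM$ and bounded $\zeta$,
\[
\big|\Delta_v^{k+1}\big[s^{-r}h_s(F_s^j(x+s\zeta))\big]\big|\le K\beta|A^j(x)v|^r+o(1).
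\]
We apply this to $h_s=u_s$, with $\beta=K$. We also apply it to $h_s=S_2(\cdot,u_s)-B_ju_s$, for which $\beta$ may be taken arbitrarily small by (\ref{c2}). Set $W_j(\zeta)=s^{-r}u_s(F_s^j(x+s\zeta))$. Using (\ref{inv}), and $x_j\ne x$ for $j\ne0$, we obtain
\begin{align}
|\Delta_v^{k+1}W_j|&\le K|A^j(x)v|^r+o(1),\label{W1}\\
\Delta_v^{k+1}\big(W_j-B_{j-1}W_{j-1}\big)&=\delta_{j0}\,\eps_2\,\Delta_v^{k+1}\big(\chi(\zeta/R)\cos\eta\zeta\big)\,w+o(1).\label{W2}
\end{align}

Let $\langle h\rangle$ be the mean of $2\cos(\eta\zeta)h(\zeta)$ over $|\zeta|\le R$. If $\eta(v)=\pi$ and $h$ is bounded, a change of variables gives $\langle\Delta_vh\rangle=-2\langle h\rangle+O(1/R)$. For such $v$, put
\[
\xi_j(v)=\eps_2^{-1}(-2)^{-k-1}\langle\Delta_v^{k+1}W_j\rangle .
\]
Evaluating $\langle\Delta_v^{k+1}\Delta_{v'}^{k+1}W_j\rangle$ in both orders shows that $\xi_j(v)-\xi_j(v')=O(1/R)$ for small $s$, with a constant independent of $R$ and $s$.

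Fix one $v$ and let $\xi_j=\xi_j(v)$. By (\ref{W2}), $(\LL\xi)_j=\delta_{j0}w+O(1/R)+o(1)$. For each $j$ there is $v'$ with $\eta(v')=\pi$ and $|A^j(x)v'|=\pi/|\eta_j|$. Using it in (\ref{W1}) gives $|\xi_j|\le K|\eta_j|^{-r}+O(1/R)+o(1)$. Now take $R$ large and then $s$ small.\done

\subsection{The splitting of the normal bundle}

\begin{prop}\label{split}
There are a continuous $B$-invariant splitting $N=E^s\oplus E^u$, with $B$ invertible on $E^u$, and $\theta<1$ such that
\begin{equation}\label{dom}
\|B^n(x)|_{E^s}\|\le K\theta^nm(A^n(x))^r,\qquad
\|(B^n(x)|_{E^u})^{-1}\|\le K\theta^n\|A^n(x)\|^{-r}.
\end{equation}
\end{prop}

\paragraph{Proof.}
Let $Z_\eta$ be the Banach space of sequences with $|\eta_j|^r|\xi_j|\to0$ as $|j|\to\infty$. The operator $\LL$ is bounded on $Z_\eta$, and bounded below by Lemma \ref{inj}. Multiplying the sequence of Lemma \ref{surj} by $1-|j|/n$ shows that $(\delta_{j0}w)_j$ lies in the closure of its range. The same holds at every index. So $\LL$ is invertible, with $\|\LL^{-1}\|\le K$.

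Conjugation by the weights $\theta^{-|j|}$ changes $\LL$ by $O(1-\theta)$. Hence, for a fixed $\theta$ near $1$, the solution $\xi_j=\GG_j(x,\eta)w$ of $\LL\xi=(\delta_{j0}w)_j$ satisfies
\begin{equation}\label{green}
|\eta_j|^r\|\GG_j(x,\eta)\|\le K\theta^{|j|}|\eta|^r .
\end{equation}

We claim that $\GG_j$ does not depend on $\eta$. The covectors with $|\eta_j|\le j^{-2}\|A^j(x)^{-1}\|$ lie in a slab of width $2j^{-2}$. By the Borel--Cantelli lemma, some $\eta^*$ in the unit ball satisfies the opposite inequality for all large $|j|$. By (\ref{green}), the solution for $\eta^*$ then belongs to every $Z_\eta$, and uniqueness proves the claim. Maximizing (\ref{green}) over unit covectors gives
\begin{equation}\label{green2}
\|\GG_j(x)\|\le K\theta^{|j|}m(A^j(x))^r\qquad(j\in\mathbb Z).
\end{equation}

Let $E^s_x$ consist of the values $\xi_0$ of solutions of $\xi_{j+1}=B_j\xi_j$ on $j\ge0$ with $|\eta_j|^r|\xi_j|\to0$. Define $E^u_x$ in the same way, using $j\le0$. Injectivity of $\LL$ shows that these spaces meet trivially, and that the backward solution through a vector of $E^u_x$ is unique. The identity $w=\GG_0w-B_{-1}\GG_{-1}w$ shows that $\GG_0(x)$ is the projection onto $E^s_x$ along $E^u_x$. Thus the splitting is invariant, and $B$ is bijective on $E^u$. The forward solution through $w\in E^s_x$ is $\GG_jw$, and the backward solution through $w\in E^u_x$ is $-\GG_jw$, $j<0$. So (\ref{green2}) gives (\ref{dom}).

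Finally, truncate $(\GG_j(x)w)$ to $|j|\le n$ and regard it, in charts, as a sequence along the orbit of a nearby point $x'$. It solves the equation for $x'$ with an error of norm at most $(K\theta^n+o(1))|w|$ as $x'\to x$. Since $\|\LL^{-1}\|\le K$, the projection $\GG_0$ is norm continuous.\done

\subsection{Sinks and sources}

For a point $p$ of period $q$, write $\bA=A^q(p)$ and $\bB=B^q(p)=\bB_s\oplus\bB_u$. Let $\lambda_-$ and $\lambda_+$ be the least and greatest moduli of the eigenvalues of $\bA$. By (\ref{dom}),
\begin{equation}\label{gap}
\spr\bB_s<\lambda_-^r,\qquad \spr\bB_u^{-1}<\lambda_+^{-r}.
\end{equation}

\begin{lemma}\label{source}
If $\lambda_->1$, then $\spr\bB_s<1$. If $\lambda_+<1$, then $\spr\bB_u^{-1}<1$.
\end{lemma}

\paragraph{Proof.}
Suppose that $\lambda_->1$ and $\spr\bB_s\ge1$.

\emph{Creating a spectral gap.} A spectral value $z$ of $\bB_s$ of maximal modulus has unit approximate eigenvectors $e$ in the complexification. If $z$ is real, they can be taken real. If not, their real and imaginary parts are uniformly independent, since $\bB_s-z$ is bounded below on real vectors. By the Hahn--Banach theorem there are therefore arbitrarily small real operators $R$ on $E^s_p$, of rank at most two, with $(I+R)\bB_se=(1+\delta)ze$ for some $\delta>0$ and some such $e$.

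Extend $R$ by zero on $E^u_p$, and compose $S$ with $(x,y)\mapsto(x,y+\chi(x)Ry)$, where $\chi$ is a bump function at $p$. We keep the same notation for the new admissible map, which still satisfies (\ref{gap}). As $R$ has finite rank, the spectrum of the new $\bB_s$ outside the disc of radius $|z|$ is discrete, and it is nonempty. So there is $\tau>1$ such that the circle of radius $\tau$ misses the spectra of $\bA$ and $\bB$, hence that of $L=DS^q(p)$, and $\bB_s$ has spectrum outside it. In the outer spectral subspace of $L$, choose $v$ whose normal component is a nonzero vector of $E^s_p$.

\emph{A backward orbit.} Let $\beta>0$ be small. Take $p_0\ne p$ in $M$ close to $p$, and put $p_j=f^{qj}(p_0)$ for $j\le0$. The maps $\zeta\mapsto S^q(p_j+\zeta)-p_{j+1}-L\zeta$ vanish at $0$ and have small Lipschitz constants near $0$. Apply the Lyapunov--Perron contraction in the norm $\sup_{j\le0}\tau^{-j}|v_j|$. For all small $a>0$ it yields a backward $S^q$-orbit
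\[
z_j=p_j+v_j=(x'_j,y_j),\qquad |v_j|\le Ca\tau^j,\qquad |v_0-av|\le\beta a .
\]
Since $M$ is invariant, $y_{j+1}=(\bB+E_j)y_j$ with $\|E_j\|\le\beta$.

Choose $\sigma\in(\spr\bB_s,\lambda_-^r)$ and a norm with $\|\bB_s\|<\sigma<m(\bB_u)$. For small $\beta$, the cone $|y^u|>|y^s|$ is forward invariant and does not contain $y_0$. Hence it contains no $y_j$, and so $|y^s_{j+1}|\le\sigma|y^s_j|$. Thus
\begin{equation}\label{slow}
\liminf_{j\to-\infty}|y_j|^{1/|j|}\ge\sigma^{-1}>\lambda_-^{-r}.
\end{equation}

\emph{Completing the orbit.} The point $p_0$ lies in the basin of a source. So there is a ball $O$ about $p_0$ in $M$ at positive distance from $\bigcup_{i\ne0}f^i(O)$. Let $O'$ be a smaller concentric ball. Choose $\phi$ supported in $O'$ with $\phi(x'_0)=-y_0$ and $\|\phi\|_r=O(a)$, and let $G=T_\phi\circ S$.

For small $a$, the backward $S$-orbit just constructed lies over $O$ only at $z_0$. Under $G$ it lands on $(x'_0,0)$ and then stays in $M$. Hence $y_j=u_G(x'_j)$ for $j<0$. On the other hand, $f$-orbits through $O\setminus\overline{O'}$ are $G$-orbits. So $u_G$ vanishes on an open set accumulating at $p$. Its $k$-jet at $p$ is therefore zero, and
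\[
|y_j|\le C|x'_j-p|^r .
\]
It follows that $x'_{j+1}-p=\bA(x'_j-p)+o(|x'_j-p|)$ as $j\to-\infty$, whence $\limsup|x'_j-p|^{1/|j|}\le\lambda_-^{-1}$. This contradicts (\ref{slow}).

For a sink, apply the first step to $\bB_u^{-1}$. We get $\tau<1$ and a vector $v$ in the inner spectral subspace of $L$, with nonzero normal component in $E^u_p$. The second step gives a forward orbit which remains in the cone $|y^u|>|y^s|$, so that $\liminf|y_j|^{1/j}>\lambda_+^r$. Taking $\phi(x'_0)=y_0$ supplies this orbit with a past in $M$. As before $|y_j|\le C|x'_j-p|^r$, so $\limsup|y_j|^{1/j}\le\lambda_+^r$, a contradiction.\done

\begin{thm}\label{thmA}
Let $r>1$ be real, let $S$ be of class $C^{\lceil r\rceil}$, and let $M$ be a closed invariant manifold of positive dimension, as in Section 2.1. Then $M$ is $C^r$-persistent if and only if it is $r$-normally hyperbolic. In that case $u_G\to0$ in $C^r$ as $G\to S$ in $C^r$.
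\end{thm}

\paragraph{Proof.}
In view of Propositions \ref{suff} and \ref{split}, we need only show that persistence forces $\|B^n|_{E^s}\|$ and $\|(B^n|_{E^u})^{-1}\|$ to decay exponentially, uniformly on $M$.

If the first does not, (E1) gives an ergodic $\mu$ with $\int\log\|B^n|_{E^s}\|\,d\mu\ge0$ for all $n$. By (\ref{dom}), $\int\log\|Df^{-n}\|\,d\mu<0$ for large $n$. By (E3), $\mu$ is carried by a periodic source, where $\spr\bB_s\ge1$. This contradicts Lemma \ref{source}. In the same way, failure of the second produces a sink with $\spr\bB_u^{-1}\ge1$.\done

Every perturbation used above is a composition of $S$ with maps that are $C^r$-close to the identity. In finite dimensions these can be cut off to give global diffeomorphisms. So if $S$ is a diffeomorphism, it is enough to assume persistence among diffeomorphisms.

\section{Overflowing manifolds}

In this section $r\ge1$, and $M$ is overflowing and stably $C^r$-persistent. For an admissible map $S'$ we have $u_{S'}=0$, because every point of $M$ ends arbitrarily long orbit segments in $M$. Define the normal growth rate of an admissible map by
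\[
\lambda(S)=\lim_{n\to\infty}\frac1n\max_{x\in M}\log\|B^n(g^nx)\| .
\]

\subsection{Normal contraction}

The next lemma adapts the usual proof of instability by linearization \cite[\S5.1]{He} to a typical orbit of an invariant measure.

\begin{lemma}\label{instab}
If $S$ is admissible and of class $C^2$ near $M$, then $\lambda(S)\le0$.
\end{lemma}

\paragraph{Proof.}
Suppose $\lambda=\lambda(S)>0$. Let $\mu$ be the $g$-ergodic measure given by (E1), and put $\delta=\lambda/8$. For a typical point $x$, write $x_j=g^{|j|}(x)$, $A_j=Df(x_j)$ and $B_j=B(x_j)$ for $j\le0$. The following hold with $C$ independent of $n$.
\begin{itemize}
\item[(a)] $\|B_{j-1}\cdots B_i\|\le Ce^{\lambda(j-i)+\delta|i|}$ for $i\le j\le0$.
\item[(b)] For infinitely many $n$, there is a solution of $\xi_{j+1}=B_j\xi_j$ on $[-n,0]$ with $|\xi_0|=1$ and $|\xi_j|\le Ce^{(\lambda-\delta)j}$.
\item[(c)] The equation $\zeta_{j+1}=A_j\zeta_j+b_j$ on $[-n,0]$ has a linear solution operator such that $|b_j|\le e^{3\lambda j/4}$ for all $j$ implies $|\zeta_j|\le Ce^{\lambda j/2}$.
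\end{itemize}
For (a), choose $l$ and $c'>0$ so that $\psi=l^{-1}\log(\|B^l\|+c')$ has mean less than $\lambda+\delta/3$. Submultiplicativity bounds the logarithm of the left side by $C+\psi(x_i)+\dots+\psi(x_{j-1})$, and Birkhoff's theorem applies. For (b), take $n$ from (E2) and choose $\xi_{-n}$ nearly realizing $\|B^n(x_{-n})\|$. For (c), expand in an Oseledets basis of solutions, whose angles decay at most subexponentially. Sum the components with exponent less than $3\lambda/4$ forward from $-n$, and the others backward from $0$.

In charts centered at the points $x_j$, the orbit equations are
\[
\zeta_{j+1}=A_j\zeta_j+b_j,\qquad y_{j+1}=B_jy_j+h_j,
\]
where $|b_j|\le C(|\zeta_j|^2+|y_j|)$ and $|h_j|\le C(|\zeta_j|+|y_j|)|y_j|$. Fix a small $c>0$, independent of $n$, and take $n$ as in (b). Given a sequence with $|\zeta_j|\le c^{2/3}e^{\lambda j/2}$, solve the second equation from $y_{-n}=c\xi_{-n}$. We claim that
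\[
|y_j-c\xi_j|\le Cc^{17/12}e^{\lambda j},\qquad |y_j|\le c^{3/4}e^{3\lambda j/4}.
\]
Indeed, the second bound at the times $i<j$ gives $|h_i|\le Cc^{17/12}e^{5\lambda i/4}$. Then (a) gives the first bound at time $j$, and (b) gives the second.

Consequently $|b_j|\le Cc^{3/4}e^{3\lambda j/4}$. The operator in (c) returns a sequence bounded by $Cc^{3/4}e^{\lambda j/2}\le c^{2/3}e^{\lambda j/2}$. By Brouwer's theorem this procedure has a fixed point, which is an orbit segment of length $n$ in $V$ with $|y_0|\ge c/2$. Since $n$ is arbitrarily large and $u_S=0$, this contradicts Definition \ref{pers}(b).\done

\subsection{Comparison with the tangential rates}

\begin{lemma}\label{unif}
If $S$ is admissible and $\lambda(S)<0$, then $\|B^n(x)\|\le Km(A^n(x))^r$ for all $n\ge1$ and $x\in g^n(M)$.
\end{lemma}

\paragraph{Proof.}
The condition $\lambda(S)<0$ is open. By (R), we may assume that $x$ is a nonperiodic interior point of $g^n(M)$. Let $\Phi$ be a bump function supported in the open unit ball, with $\Phi(0)=1$. Let $w\in N_x$ have a small uniform length $\eps_3$. Set $\phi_s(x+s\zeta)=s^r\Phi(\zeta)w$, $G_s=T_{\phi_s}\circ S$ and $u_s=u_{G_s}$.

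Every point of the graph of $u_s$ has a backward orbit $(p_j,y_j)_{j\le0}$ in the graph. For $j<0$ this orbit stays at a fixed distance from $\partial V$. As $s\to0$, its segments of any fixed length are therefore close to $S$-orbit segments in $V$. Attraction for $S$ gives $\|u_s\|_0\to0$.

Thus $y_{j+1}=B'_jy_j+\phi_s(p_{j+1})$, where products of a fixed number of the $B'_j$ are close to products of $B$ along $f$-orbits. Since $\lambda(S)<0$, there are $C$ and $\theta<1$, depending on $S$, with
\[
|y_0-\phi_s(p_0)|\le C\sum_{j<0}\theta^{|j|}|\phi_s(p_j)| .
\]
Hence $\|u_s\|_0=O(s^r)$. If $p_0=x+s\zeta$, then $p_j\to g^{|j|}(x)\ne x$ for each $j<0$. So $s^{-r}u_s(x+s\zeta)\to\Phi(\zeta)w$.

In the coordinates of (\ref{blow}), $G_s^n$ tends to $(\zeta,\hat y)\mapsto(A^n\zeta+H\hat y,B^n\hat y)$, where $H$ is linear and vanishes if $r>1$. The functions $U_s=s^{-r}u_s(f^nx+s\,\cdot)$ are bounded, and their top-order $C^r$ seminorms are at most $K$. They are therefore equicontinuous, and invariance gives
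\[
U_s\big(A^n\zeta+\Phi(\zeta)Hw\big)\longrightarrow\Phi(\zeta)B^nw .
\]
Let $v$ be a unit vector. If $r>1$, the difference $\Delta_{A^nv}^{k+1}U_s(0)$ tends to $\pm B^nw$, so $|B^nw|\le K|A^nv|^r$. If $r=1$, comparing $0$ with any $\zeta$ of norm at least $1$ gives $|B^nw|\le K|A^n\zeta-Hw|$. One of the two vectors $\zeta=(A^n)^{-1}Hw\pm v$ has norm at least $1$, so again $|B^nw|\le K|A^nv|$.\done

\begin{thm}\label{thmB}
Let $r\ge1$ be real, let $S$ be of class $C^{\lceil r\rceil}$, and let $M$ be an overflowing manifold of positive dimension. If $r=1$, assume that $N$ is a Hilbert bundle. Then $M$ is stably $C^r$-persistent if and only if Condition \ref{NH} holds. In that case $u_G\to0$ in $C^r$ as $G\to S$ in $C^r$.
\end{thm}

\paragraph{Proof.}
Sufficiency and convergence are Proposition \ref{suff}. For necessity, consider admissible maps $S'$ within $\kappa/4$ of $S$. Fix $t>0$ so small that they remain admissible when their fiber component is multiplied by $e^t$ or $e^{2t}$. Suppose that $S'$ is $C^2$ near $M$. Apply Lemma \ref{instab} with the factor $e^{2t}$, and then Lemma \ref{unif} with the factor $e^t$. For the linearization of $S'$, this gives
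\begin{equation}\label{both}
\lambda(S')\le-2t,\qquad \|B^n(x)\|\le Ke^{-tn}m(A^n(x))^r .
\end{equation}
If $r>1$, we take $S'=S$ and are done.

Let $r=1$. Embed $N$ in a Hilbert space, linearly on fibers, and let $\mathcal R$ be a smooth retraction of a neighborhood onto $N$. Choose a smooth $f'$ which is $C^1$-close to $f$, and a smooth $P$ which is uniformly close to $\partial_yS(\cdot,0)$. With a bump function $\chi$ equal to $1$ near $0$, put
\[
S'=\mathcal R\circ\Big[S+f'-f+\chi(|y|^2/c^2)\big(f+Py-S\big)\Big].
\]
For small $c$, this map is admissible, smooth near $M$, and as close to $S$ in $C^1$ as we please. Since $K$ and $t$ are uniform, the second inequality of (\ref{both}) passes to $S$.

If $\lambda(S)\ge0$, then this inequality, (E1) and (E3) give a periodic orbit with $\spr\bB\ge1$, as in the proof of Theorem \ref{thmA}. We may choose $f'=f$ and $P=\partial_yS$ on that finite orbit. Then $\lambda(S')\ge0$, contrary to (\ref{both}).\done

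\section{Application to gradient-like PDEs}

Let $S$ be the time-$\tau$ map of a semilinear parabolic equation $\dot u+\mathcal Au+R(u)=0$ on a Hilbert space, as in \cite[\S3]{JS}. Assume that $S$ and an overflowing manifold $M$ are of class $C^{\lceil r\rceil}$. By Theorem \ref{thmB}, the rate conditions of \cite{JS} cannot be weakened if $M$ is to remain an attracting manifold under every $C^1$ approximation of $S$. When the dynamics on $M$ is gradient-like, the criterion can be read off at the equilibria.

\begin{cor}
Let $r\ge1$, and suppose that every backward orbit in $M$ approaches the set of equilibria. Then $M$ is stably $C^r$-persistent if and only if
\[
\spr B(e)<\min\{1,\lambda_-(e)\}^r
\]
at every equilibrium $e\in M$. Here $\lambda_-(e)$ is the least modulus of an eigenvalue of $Df(e)$.
\end{cor}

\paragraph{Proof.}
By Poincar\'e recurrence, the ergodic measures of $g$ are point masses at equilibria. Apply (E1) to $\log\|B^n(g^nx)\|$ and to $\log\|B^n(g^nx)\|+r\log\|Dg^n(x)\|$. This shows that the stated inequalities are equivalent to Condition \ref{NH}, and Theorem \ref{thmB} applies.\done

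\section{Appendix}

We show that Theorem \ref{thmA} fails in infinite dimensions, for every $r\ge2$, when $M$ is a point.

Let $E$ be a separable infinite-dimensional real Hilbert space, and let $\sigma$ be the right shift on $\mathbb H=\ell^2(\mathbb N,E)$. Choose a linear isometry $J:\mathbb H\otimes\mathbb H\to\ker\sigma^*$, and put
\[
S(y)=Ly+Q(y),\qquad L=\sqrt2\,\sigma-I,\qquad Q(y)=J(y\otimes y).
\]
The spectrum of $L$ is the disc $|z+1|\le\sqrt2$. So the origin is not hyperbolic, but $I-L$ is invertible.

\begin{prop}
There are $\rho,\kappa>0$ such that every map $G$ within $C^2$ distance $\kappa$ of $S$ on the ball of radius $\rho$ has exactly one two-sided orbit in that ball. This orbit is a fixed point, which tends to $0$ as $G\to S$.
\end{prop}

\paragraph{Proof.}
For $\kappa\ll\rho$, the implicit function theorem gives a fixed point $p=O(\|G-S\|_0)$. Suppose that along a sequence with $\kappa\ll\rho\to0$ there is another orbit $p+y_j$, and let $\delta=\sup|y_j|$. With $L'=DG(p)\to L$, we have
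\begin{equation}\label{orb}
y_{j+1}-L'y_j=Q(y_j)+o(\delta^2)
\end{equation}
uniformly in $j$.

Smooth operator-valued functions on $|z|=1$ act on bounded sequences, with $z$ acting as the shift $y_j\mapsto y_{j+1}$. The norm of this action is at most the sum of the norms of the Fourier coefficients. The operator $z-L$ is bounded below by $\big||z+1|-\sqrt2\big|$, so it has a smooth left inverse away from $z=\pm i$. Also $z^2+1$ is a limit, in the norm just described, of smooth functions vanishing near $\pm i$. Since $(z-L)y=o(\delta)$, it follows that
\begin{equation}\label{quarter}
y_{j+2}=-y_j+o(\delta).
\end{equation}

Let $\Omega(z)$ be the orthogonal projection onto $\ker(z-L')^*$, multiplied by a fixed narrow bump function equal to $1$ at $z=-1$. This function is uniformly smooth and annihilates $z-L'$. Moreover $\Omega(1)=0$, and $\Omega(-1)$ tends to the projection onto $\ker\sigma^*$. By (\ref{quarter}), $Q(y_{j+2})=Q(y_j)+o(\delta^2)$. Applying $\Omega$ to (\ref{orb}) therefore gives $Q(y_j)-Q(y_{j+1})=o(\delta^2)$.

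Choose $j$ with $|y_j|\ge\delta/2$. As $J$ is an isometry, $y_{j+1}=\pm y_j+o(\delta)$. Applying $L$ gives $y_{j+2}=y_j+o(\delta)$, which contradicts (\ref{quarter}).\done

\end{document}
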